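\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem*{prope}{Proposition E}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cp}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ring}{\mathcal{R}}
\newcommand{\ind}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\action}{f_\sharp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\kod}{kod}

\title[Stable models for maps with invariant two-forms]{Stable models for surface maps with invariant meromorphic two-forms}
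\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a rational self-map of a complex projective surface, and suppose that $f^*\eta=\delta\eta$ for a non-zero meromorphic two-form $\eta$ and some $\delta\in\C^*$. We prove that $f$ has a smooth algebraically stable model, except possibly when $|\delta|\geq 2$ and $\eta$ is birationally a constant multiple of $\frac{dx\wedge dy}{xy}$. The exception is necessary. There is no hypothesis on the zeros of $\eta$ or on the dynamical degrees of $f$, and no need to pass to an iterate. In particular, every plane rational map with non-zero constant Jacobian can be stabilized, which settles the Euclidean case left open by Diller and Lin. We also show that if the zeros of $\eta$ cannot be removed birationally, then $f$ preserves a fibration.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

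\section{Introduction}
\label{introduction}

A dominant rational self-map $f:S\to S$ of a smooth complex projective surface is \emph{algebraically stable} if $(f^n)^*=(f^*)^n$ on $\mathrm{Pic}(S)$ for all $n\geq 1$. For such a map the growth of degrees is a matter of linear algebra, and the first dynamical degree $\lambda_1=\lim\|(f^n)^*\|^{1/n}$ is an eigenvalue of an integer matrix. So one would like to know when a given map becomes stable on some \emph{model} of $S$, by which we always mean a smooth projective surface birational to $S$. Birational maps always do \cite{DF}. Some monomial maps do not \cite{Fa}, and $\lambda_1$ can even be transcendental \cite{BDJ}.

Diller and Lin \cite{DL} took up this problem for maps that \emph{preserve} a non-zero meromorphic two-form $\eta$, in the sense that $f^*\eta=\delta\eta$ with $\delta\in\C^*$. They showed that if $\lambda_1$ differs from the topological degree $\lambda_2$, then $\eta$ has no zeros on some model. On a rational surface a zero-free form is birationally equivalent to one of three kinds: a form with poles along a smooth cubic, a constant multiple of $\frac{dx\wedge dy}{xy}$, or the Euclidean form $dx\wedge dy$. We call any form equivalent to one of the second kind \emph{toric}.

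In their terminology, an \emph{elaboration} of a zero-free form is a composition of point blowups that creates no zeros, and $f$ is \emph{corrigible} if every elaboration is dominated by another on which $f$ is algebraically stable. Their Theorem D reduces corrigibility to a condition on the orbits of the poles of $\eta$. They verified the condition when the polar divisor is smooth and reduced. For toric forms with $|\delta|=\lambda_2$ they decided it, up to iteration, by means of a rotation number. The Euclidean case remained open. Our main result says that outside the toric case there is no obstruction at all.

\begin{thma}
Let $f:S\to S$ be a rational map and $\eta\neq 0$ a meromorphic two-form with $f^*\eta=\delta\eta$, $\delta\in\C^*$. Assume that $\eta$ is not toric, or that $|\delta|=1$. Then $f$ is algebraically stable on some model of $S$. If moreover $\eta$ has no zeros on $S$, then $f$ is corrigible.
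\end{thma}

When $\eta$ is toric, $\delta$ is an integer \cite[\S6]{DL}. So the theorem omits only toric forms with $|\delta|\geq 2$, and for every integer $\delta\geq 2$ there is a monomial map for which its conclusion fails (Example \ref{monomial}).

\begin{corb}
Under the hypotheses of Theorem A, $\lambda_1(f)$ is an algebraic integer. In particular, let $f:\cp^2\to\cp^2$ be a rational map whose Jacobian determinant in affine coordinates is a non-zero constant. Then $f$ becomes algebraically stable after finitely many blowups over the line at infinity, and the sequence $\deg f^n$ satisfies a linear recurrence with integer coefficients.
\end{corb}

Non-invertible maps with constant Jacobian are plentiful. One can compose polynomial automorphisms in any order with the maps $(x,y)\mapsto(R(x),y/R'(x))$, $R\in\C(x)\setminus\C$, which are attributed to Cantat in \cite{DL}.

Other stabilization theorems for non-invertible surface maps rest on different structures. Favre and Jonsson \cite{FJ} stabilize an iterate of any polynomial map of $\C^2$; see Abboud \cite{Ab} for related work on affine surfaces. Birkett \cite{Bi2}, extending DeMarco and Faber \cite{DeF}, stabilizes skew products on ruled surfaces when the base map has no superattracting cycle. Corollary B assumes neither an invariant affine surface nor an invariant ruling.

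Two further results go into Theorem A. The first concerns the zeros of $\eta$.

\begin{thmc}
Suppose that $f:S\to S$ preserves $\eta$. Then either $\eta$ has no zeros on some model of $S$, or there is a non-constant rational function $R$ on $S$ such that $R\circ f=aR+b$ with $a\in\C^*$ and $b\in\C$.
\end{thmc}

The second alternative forces $\lambda_1=\lambda_2$ (see \cite[Lemma 4.1]{DDG}), so this contains \cite[Theorem A]{DL}. It also supplies the invariant fibration asked about at the end of \cite[\S4]{DL}; Proposition \ref{trichotomy} gives a more precise statement.

The second result makes no reference to a form. We say that $f:X\to X$ is \emph{crepant} for a divisor $\Delta$ on $X$ if it preserves the log discrepancy function of the pair $(X,\Delta)$, as in \eqref{crepant} below. The basic example is $\Delta=-\Div\eta$.

\begin{thmd}
Let $f:X\to X$ be a dominant rational map that is crepant for an effective integral divisor $\Delta$ with simple normal crossing support. Suppose that no two components of $\Delta$ with coefficient one meet. Then there is a modification $\pi:Y\to X$ such that $\pi^*\Delta-K_{Y/X}$ is effective and $f$ is algebraically stable on $Y$.
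\end{thmd}

To prove this we blow up images of contracted curves for as long as they threaten to reach the indeterminacy set. If the process never ended, it would produce an infinite sequence of infinitely near points, which we call a cascade. We show that away from a finite set of such points $f$ is monomial, and deduce that the orders of the poles created along a cascade are bounded. This forces the cascade to accumulate at a periodic point on a simple pole. That point can be neither attracting, nor indifferent, nor repelling, which is absurd. The language of primes and elaborations comes from \cite{DL}. The bound on pole orders plays the part that bounds on fiber multiplicities play in \cite{DeF,Bi2}.

Theorem A and \cite[Theorem F]{DL} together decide whether some iterate of $f$ has a stable model in all cases but one: $\eta$ toric and $2\leq|\delta|<\lambda_2$. We do not obtain a criterion in this range, but we show that both outcomes occur there.

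\begin{prope}
Among the maps preserving $\frac{dx\wedge dy}{xy}$ there is a corrigible one with $(\delta,\lambda_2)=(4,8)$, and there is one with $(\delta,\lambda_2)=(13,26)$ no iterate of which is algebraically stable on any model.
\end{prope}

Section \ref{background} contains background and the construction of cascades. Theorem C is proved in \S\ref{zeros}. We give local normal forms in \S\ref{local}, prove Theorems A and D and Corollary B in \S\ref{stability}, and treat the toric examples in \S\ref{toric}.

\section{Rational maps, primes and infinitely near points}
\label{background}

All surfaces are smooth, complex and projective, and all self-maps are dominant. A \emph{modification} is a composition of point blowups. We fix a rational map $f:X\to X$ and write $f_Y$ for the induced map on a model $Y$. By \cite{FS} and \cite[Theorem 1.14]{DF}, $f_Y$ is algebraically stable if and only if it contracts no curve to a point whose forward orbit meets its indeterminacy set. Standard facts about surfaces can be found in \cite{BHPV}.

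\subsection{Primes and log discrepancies}
A \emph{prime} $E$ is an irreducible curve in some model, two such curves being identified when they define the same valuation $\ord_E$ on $\C(X)$. For each prime $E$ there are a unique prime $\action E$ and an integer $m(f,E)\geq 1$ such that
$$
\ord_E(g\circ f)=m(f,E)\ord_{\action E}(g)\qquad\text{for all } g\in\C(X)^*.
$$

Let $\Delta$ be an integral divisor on $X$, and let $\pi:Y\to X$ be a modification in which $E$ appears. We write $\ord_E(\Delta)$ for the coefficient of $E$ in $\pi^*\Delta$, and set $\Delta_Y=\pi^*\Delta-K_{Y/X}$. The \emph{log discrepancy} $A_\Delta(E)$ is one minus the coefficient of $E$ in $\Delta_Y$. We call $f$ \emph{crepant} for $\Delta$ if
\begin{equation}
\label{crepant}
A_\Delta(E)=m(f,E)\,A_\Delta(\action E)\qquad\text{for every prime } E.
\end{equation}
For $\Delta=-\Div\eta$ we have $A_\Delta(E)=\ord_E(\eta)+1$. If $f$ preserves $\eta$, then \eqref{crepant} is the Hurwitz formula at a general point of $E$. When $\Delta$ is effective, we call $\pi$ an \emph{elaboration} if $\Delta_Y$ is effective too. Embedded resolution only blows up points of the support, so there is always an elaboration for which $\Delta_Y$ has simple normal crossing support.

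\subsection{Infinitely near points}
A \emph{point over $X$} is a point $p$ in a modification of $X$, two such points being identified when they have the same local ring $(\OO_p,\mm_p)$ in $\C(X)$. We write $p\leq q$, and call $p$ an \emph{ancestor} of $q$, if $\OO_q$ dominates $\OO_p$. The ancestors of a point form a finite chain. Let $E_p$ be the prime obtained by blowing up $p$; its points are the \emph{children} of $p$. A prime is \emph{centered at} $p$ if its valuation ring dominates $\OO_p$, that is, if it equals $E_q$ for some $q\geq p$. A modification $Y$ is determined by the finite set of points blown up, and the points of $Y$ are the minimal points outside this set.

We say that $f$ \emph{sends $p$ to $q$} if $\OO_p$ dominates $f^*\OO_q$. This means that $f$ induces a holomorphic germ from $p$ to $q$. Let $\ind$ be the set of points that are not sent anywhere. These are the points one must blow up to resolve the indeterminacy of $f:X\to X$, so $\ind$ is finite and contains the ancestors of its elements. For $p\notin\ind$ we define two points
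$$
\phi(p)\leq\psi(p)
$$
as follows: $\phi(p)$ is the largest point to which $p$ is sent, and $\action E_p=E_{\psi(p)}$.

\begin{lem}
\label{basic}
Let $p\notin\ind$.
\begin{enumerate}
\item If $p\leq p'$, then $\phi(p)\leq\phi(p')$.
\item Suppose $f$ sends $p$ to $q$. Then $q\neq\phi(p)$ if and only if the ideal $(f^*\mm_q)\OO_p$ is principal. In that case there is a curve $C$ through $p$ such that $\action C$ is centered at $q$.
\item If the germ from $p$ to $\phi(p)$ is invertible, then $\phi$ and $\psi$ agree on the tree of points $\geq p$, and they map it isomorphically to the tree of points $\geq\phi(p)$.
\end{enumerate}
\end{lem}

\begin{proof}
Items (1) and (3) are immediate. The equivalence in (2) is the universal property of the blowup of $q$. For $C$ take a component of the zero set of a generator of the ideal.
\end{proof}

\subsection{A stabilization procedure}

\begin{defn}
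A point $p$ is \emph{fragile} if $\phi^n(p)\in\ind$ for some $n\geq 0$. A \emph{cascade} is an infinite sequence $p_0,p_1,\dots$ of distinct fragile points outside $\ind$ such that $\phi(p_n)\leq p_{n+1}\leq\psi(p_n)$ for all $n$.
\end{defn}

Ancestors of fragile points are fragile, by Lemma \ref{basic}(1). Note also that a cascade cannot satisfy $p_{n+1}=\phi(p_n)$ for all large $n$, since its late terms would then not be fragile. The following procedure is a variant of those in \cite{DF,Bi1}.

\begin{prop}
\label{procedure}
Let $Y_0=X$. If $f_{Y_{i-1}}$ contracts some curve to a fragile point $q_i\in Y_{i-1}$, let $Y_i$ be the blowup of one such point. Otherwise stop.
\begin{enumerate}
\item If the procedure stops at $Y$, then $f_Y$ is algebraically stable.
\item If it never stops, then there is a cascade made of points $q_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose it stops at $Y$, and let $p\in Y$ be a point that is not fragile. Then $\phi(p)$ is defined and not fragile, so it has not been blown up. Hence $\phi(p)\geq q$ for some $q\in Y$, and $f_Y$ is holomorphic at $p$ with value $q$. By Lemma \ref{basic}(2), either $q=\phi(p)$ or $f_Y$ contracts a curve to $q$. In both cases $q$ is not fragile. So the non-fragile points of $Y$ form a forward invariant set on which $f_Y$ is holomorphic. This set contains the image of every contracted curve, which proves (1).

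Suppose the procedure never stops. Among the curves $C\subset Y_{i-1}$ with $\action C$ centered at $q_i$, choose one, $C_i$, that appears as early as possible in the sequence $Y_0,Y_1,\dots$. Call $q_i$ a root if $C_i$ appears in $X$. Otherwise $C_i=E_{q_h}$ for some $h<i$, and we draw an arrow from $q_h$ to $q_i$. The map $f_X$ contracts finitely many curves, and each prime is centered at finitely many points. So we obtain an infinite forest with finitely many roots and finite branching. By K\"onig's lemma it has an infinite path, which we may assume avoids $\ind$.

Consider an arrow from $q_h$ to $q_i$ on this path. By construction $q_i\leq\psi(q_h)$, so $q_i$ is comparable with $\phi(q_h)$. If $q_i<\phi(q_h)$, then Lemma \ref{basic}(2) gives a curve $C\subset Y_{h-1}$ with $\action C$ centered at $q_i$, contrary to the choice of $C_i$. Hence the path is a cascade.
\end{proof}

\section{Zeros of invariant two-forms}
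\label{zeros}

In this section we prove Theorem C. Let $f$ preserve $\eta$. On any model $X$ write $\Div\eta=D^+-D^-$, where $D^\pm$ are effective and have no common component.

As in \cite[\S4]{DL}, we begin with a model on which $D^-$ has multiplicity at most one at each point of $D^+$. To find one, first arrange that $\Div\eta$ has simple normal crossings. Blowing up a crossing of curves with log discrepancies $\alpha>0>\beta$ replaces it by crossings with log discrepancies $(\alpha,\alpha+\beta)$ and $(\alpha+\beta,\beta)$. By the Euclidean algorithm, finitely many such blowups remove all crossings with opposite signs, and then zeros meet only simple poles.

\begin{lem}
\label{invariantspace}
On such a model, $f^*$ maps the space $H^0(X,nD^+)\subset\C(X)$ bijectively to itself for every $n\geq 0$.
\end{lem}

\begin{proof}
Let $C\subset X$ be an irreducible curve, $E=\action C$ and $m=m(f,C)$. We claim that
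$$
m\ord_E(D^+)\leq\ord_C(D^+).
$$
We may assume that the image of $E$ in $X$ lies in $\supp D^+$. Near this image $D^-$ is zero or a smooth reduced curve, of which $E$ is not a component. Hence $A_{D^-}(E)\geq 1$. Since $\ord_E(\eta)+1=A_{D^-}(E)+\ord_E(D^+)$, we get $\ord_E(D^+)\leq\ord_E(\eta)$. By \eqref{crepant}, $m\ord_E(\eta)\leq\ord_C(\eta)$, and the claim follows.

So if $g\in H^0(X,nD^+)$, then $\ord_C(g\circ f)\geq-nm\ord_E(D^+)\geq-n\ord_C(D^+)$. Thus $f^*$ preserves the space. It is injective, and the space is finite dimensional.
\end{proof}

It follows that $f^*$ is an automorphism of the ring
$$
\ring:=\bigcup_{n\geq0}H^0(X,nD^+)
$$
of regular functions on $X\setminus\supp D^+$. Contracting a $(-1)$-curve contained in $D^+$ adds at most one point to this open set, and so leaves $\ring$ unchanged. The next lemma involves no dynamics.

\begin{lem}
\label{nonconstant}
If $D^+\neq 0$ contains no $(-1)$-curve, then $\ring\neq\C$.
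\end{lem}

\begin{proof}
Suppose $\ring=\C$. If $D>0$ is supported on $D^+$, then $h^0(nD)=1$ for all $n\geq0$. By Riemann--Roch, $D^2\leq 0$, and $D^2=0$ implies $K_X\cdot D\geq 0$. A component $C$ of $D^+$ with $K_X\cdot C<0$ would therefore be a $(-1)$-curve. So every component has $K_X\cdot C\geq0$, and
$$
0\leq K_X\cdot D^+=(D^+)^2-D^+\cdot D^-\leq 0.
$$
All three intersection numbers must vanish. Thus $D^+$ is disjoint from $D^-$, and $\chi(\OO_{D^+})=0$. In particular $h^1(\OO_{D^+})>0$.

Suppose $\kod(X)\geq0$. For some $n\geq1$ there is a non-zero function in $H^0(nD^+-nD^-)\subset\ring$. It is constant, so $D^-=0$. Then $K_X=D^+$ is nef and $\kod(X)=0$. By the classification of surfaces $K_X$ is numerically trivial, which is impossible since $D^+>0$.

Suppose $\kod(X)=-\infty$. There is a component $Z$ of $D^-$ for which $H^1(\OO_X)\to H^1(\OO_Z)$ is injective. Indeed, any component will do if $X$ is rational. Otherwise we take a component that dominates the base of the ruling, which exists because $K_X$ has degree $-2$ on a fiber. Since $H^2(\OO_X)=0$, Serre duality and the sequence $0\to\OO_X(-G)\to\OO_X\to\OO_G\to0$ give
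$$
h^0(K_X+G)=h^1(\OO_G)-h^1(\OO_X)\qquad\text{for every divisor } G\geq Z.
$$
Hence $h^0(K_X+D^++Z)-h^0(K_X+Z)=h^1(\OO_{D^+})>0$. So there is a two-form $\omega$ with $\Div\omega\geq-D^+-Z$ that has a pole along some component of $D^+$. The quotient $\omega/\eta$ is a non-constant element of $H^0(2D^+)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
Contract $(-1)$-curves in $D^+$ until none remain. If $\eta$ still has zeros, then $\ring\neq\C$ by Lemma \ref{nonconstant}. So one of the $f^*$-invariant spaces $V$ in Lemma \ref{invariantspace} is larger than $\C$. Take $R\in V$ representing an eigenvector of $f^*$ on $V/\C$.
\end{proof}

\begin{prop}
\label{trichotomy}
Suppose that $f$ preserves $\eta$, that $f$ is not birational, and that $\eta$ has zeros on every model. Then there are a model $X$, a fibration $\rho:X\to B$ over a curve, an automorphism $\sigma$ of $B$, and a finite set $P=\sigma(P)\subset B$ such that $\rho\circ f=\sigma\circ\rho$ and $\supp D^+=\rho^{-1}(P)$.
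\end{prop}

\begin{proof}
Let $X$ be the model reached in the previous proof, and let $L\neq\C$ be the fraction field of $\ring$. Then $f^*L=L$. If $\C(X)$ were finite over $L$, it would have the same degree over $L$ as its subfield $f^*\C(X)$, and $f$ would be birational. So $L$ has transcendence degree one. By Riemann--Roch, no effective divisor supported on $D^+$ has positive self-intersection.

Let $G$ be the polar divisor of a non-constant $R\in\ring$. Since $G^2\leq0$, the zeros and poles of $R$ are disjoint, and $R:X\to\cp^1$ is holomorphic. Let $\rho:X\to B$ be its Stein factorization. Every component $C$ of $D^+$ lies in a fiber, for otherwise $(nG+C)^2>0$ when $n$ is large.

Let $D'\neq0$ be the part of $D^+$ in one fiber. If $D'$ omits a component of that fiber, then Zariski's lemma gives $K_X\cdot D'=(D')^2-D'\cdot D^-<0$. Some component of $D'$ then has negative self-intersection and negative canonical degree, so it is a $(-1)$-curve. As there are none, $\supp D^+=\rho^{-1}(P)$ for a finite non-empty set $P$. Thus $\ring$ is the coordinate ring of the affine curve $B\setminus P$, and the automorphism $f^*$ of $\ring$ gives $\sigma$.
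\end{proof}

\section{Local structure of crepant maps}
\label{local}

In this section $\Delta$ is an effective integral divisor on $X$ with simple normal crossing support, $A=A_\Delta$, and $f$ is crepant for $\Delta$. A prime $E$ is a \emph{pole} if $A(E)\leq0$, and a \emph{simple pole} if $A(E)=0$. We extend $A$ homogeneously to multiples of the valuations $\ord_E$. Then \eqref{crepant} says that $A$ is invariant under pushforward of valuations by $f$.

\subsection{Polar points}
At a point $p$ of a modification $Y$ there are local coordinates, which we call \emph{adapted}, such that
$$
\Delta_Y=(1-\alpha)\{x=0\}+(1-\beta)\{y=0\}.
$$
We call the unordered pair $(\alpha,\beta)$ the \emph{type} of $p$. The monomial valuation with weights $(i,j)$ in these coordinates has log discrepancy $i\alpha+j\beta$. In particular $A(E_p)=\alpha+\beta$. The two children of $p$ on the axes have types $(\alpha,\alpha+\beta)$ and $(\alpha+\beta,\beta)$, and all the others have type $(\alpha+\beta,1)$.

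Call $p$ \emph{polar} if $A(E_p)\leq1$. Since $\Delta$ is effective, induction on the number of ancestors shows that every non-polar point has an ancestor of type $(1,1)$, that ancestors of polar points are polar, and that polar points come in three kinds.
\begin{itemize}
\item A \emph{corner} has $\alpha,\beta\leq0$. Exactly two of its children are corners.
\item A \emph{free} point has $\alpha<0$ and $\beta=1$. Exactly one of its children is a corner.
\item A \emph{simple} point has $\alpha=0$ and $\beta=1$. It has just one polar child, which is simple.
\end{itemize}
Elaborations are the modifications that blow up only polar points. No pole is centered at a simple point. If a polar point is not the child of a simple point, then all curves through it that are exceptional over $X$ are poles. Finally, $A(E)\leq1$ implies $A(\action E)\leq1$, and then $\action E$ can be centered only at polar points. Hence $\phi$ and $\psi$ take polar points to polar points, and \emph{the procedure in Proposition \ref{procedure} blows up only polar points}.

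We write $r\preceq p$ if $r\leq p$ and the points $q$ with $r\leq q\leq p$ are either all corners or all simple. When $r$ is a corner, $r\preceq p$ says exactly that $\ord_{E_p}$ is a monomial valuation with positive weights in adapted coordinates at $r$. The \emph{weight} of a polar point is $w(p)=-A(E_p)$. The list of children shows that $r\preceq p$ implies $w(r)\leq w(p)$.

\subsection{Normal forms}
A germ between two corners is \emph{monomial} if in adapted coordinates it has the form $(x^ay^bu_1,\,x^cy^du_2)$, where $u_1,u_2$ are units and $ad-bc\neq0$. Because the determinant is non-zero, the units can be removed by an analytic change of adapted coordinates in the source.

\begin{lem}
\label{monomiallemma}
Suppose $f$ sends a corner $r$ to a corner $q$ by a monomial germ, and let $r\preceq p$. Then $q\preceq\phi(p)\preceq\psi(p)$, and the germ from $p$ to $\phi(p)$ is monomial. After possibly exchanging the target coordinates, its exponents satisfy $a>c$ and $d>b$.
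\end{lem}

\begin{proof}
The germ from $p$ to $q$ is monomial. If one of its components divides the other, then the quotient is a unit times a non-constant monomial, so the germ lifts to a monomial germ into a corner child of $q$. Repeat this until neither component divides the other. By Lemma \ref{basic}(2) we have then reached $\phi(p)$, and the exponents are as stated. A monomial germ without units takes distinct monomials to distinct monomials. So it pushes $\ord_{E_p}$ forward to a monomial valuation, which means that $\phi(p)\preceq\psi(p)$.
\end{proof}

The next result is related to monomialization of morphisms of surfaces \cite{CP}, and its last item to the description of exceptional primes in \cite[\S6]{DL}. What matters here is that the target is the specific point $\phi(p)$, and that the exceptional set is finite.

\begin{thm}
\label{normalforms}
There is a finite set $\Sigma\supset\ind$, containing the ancestors of its elements, such that the following hold for each polar point $p\notin\Sigma$.
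\begin{enumerate}
\item If $p$ is a corner, so is $\phi(p)$, and the germ from $p$ to $\phi(p)$ is monomial.
\item If $p$ is free, so is $\phi(p)$, and in suitable adapted coordinates the germ is $(x^m,x^ky)$ with $0\leq k<m$.
\item If $p$ is simple, so is $\phi(p)$, and in suitable adapted coordinates the germ is $(x^m,y)$.
\end{enumerate}
In (2) and (3) the pole is $\{x=0\}$ in both source and target.
\end{thm}

\begin{proof}
Choose a modification $X'\to X$ in which $\action C$ appears for every irreducible curve $C\subset X$. Let $\Sigma_0\supset\ind$ be the finite set of points that $f$ does not send to a point of $X'$. Call a polar point \emph{good} if it lies outside $\Sigma_0$ and satisfies the relevant conclusion, and \emph{bad} otherwise.

\medskip\noindent\emph{Step 1: a free or simple point $p\notin\Sigma_0$ that is not the child of a simple point is good.}
Let $q=\phi(p)$, and let $\{x=0\}$ be the pole through $p$. Any other irreducible curve $C$ through $p$ appears in $X$ and has $A(C)=1$. So $\action C$ appears in $X'$, and it is not centered at $q$, because $q$ lies over $X'$. By \eqref{crepant}, $A(\action C)=m(f,C)=1$. It follows that the critical set of the germ from $p$ to $q$, and the preimage of the poles through $q$, are both contained in $\{x=0\}$.

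If $q$ were a corner, both components of the germ would be units times powers of $x$. They would generate a principal ideal, contrary to Lemma \ref{basic}(2). So $q$ is free or simple, and we can write the germ as $(x^m,h)$, where $\partial h/\partial y$ is a unit times $x^k$ for some $k\geq0$. After multiplying $y$ by a unit, $h=P(x)+x^ky$. The ideal $(x^m,h)$ is not principal. Hence $P$ vanishes to order greater than $k$, so that it can be absorbed into $y$, and then $k<m$.

If $p$ and $q$ have types $(\alpha,1)$ and $(\alpha',1)$, then \eqref{crepant} gives $\alpha=m\alpha'+k$. Since $\alpha,\alpha'\leq0$ and $0\leq k<m$, either both are negative or $\alpha=\alpha'=k=0$. So $p$ is good.

\medskip\noindent\emph{Step 2: corner children of good points are good, and so is the polar child of a good simple point.}
If the parent is a corner, use Lemma \ref{monomiallemma}. If the parent $p$ is free, then $f$ sends its corner child to the corner child of $\phi(p)$ by the germ $(x^{m-k}y^{m-k-1},\,x^ky^{k+1})$. The determinant is $m$, so Lemma \ref{monomiallemma} applies again. If the parent $p$ is simple, then the germ from its polar child to $\phi(p)$ is $(x^my^m,y)$. This becomes $(x^m,y)$ after $m$ blowups along the pole in the target.

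\medskip\noindent\emph{Step 3: there are finitely many bad points.}
By Step 1, a bad point outside $\Sigma_0$ is a corner or the child of a simple point. So only finitely many bad points lie in $X$, and each point has finitely many bad children. By Step 2, the parent of a bad point is bad. Suppose there are infinitely many bad points. Then K\"onig's lemma gives a sequence $p_0<p_1<\cdots$ of bad points outside $\Sigma_0$, each a child of the one before, which are all corners or all simple. We show that $p_n$ is good for large $n$.

Suppose first that, after discarding finitely many terms, all $p_n$ lie on one pole $C$. This is automatic if they are simple. Take adapted coordinates $(x,y)$ at $p_0$ with $C=\{x=0\}$. Then $(x_n,y)=(x/y^n,y)$ are adapted coordinates at $p_n$. If $g$ is a rational function with $\ord_C(g)=i$, and if $(g/x^i)|_C$ has order $j$ at $p_0$, then for large $n$ the function $g$ is a unit times $x_n^iy^{ni+j}$ at $p_n$.

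Choose a point $q$ on the pole $\action C$ that represents the image of $p_0$ under the induced map of curves $C\to\action C$. Replacing $q$ by its child on $\action C$, we may assume that $q$ is not free. Apply the last observation to the pullbacks of affine coordinate functions vanishing at $q$, and of adapted coordinates at $q$. We find that for large $n$, $f$ sends $p_n$ to $q$ by a germ
$$
(x_n^my^bu_1,\;y^du_2),\qquad m,d\geq1,\quad b\geq0,
$$
where $u_1,u_2$ are units. If $p_n$ is a corner, then the pole $\action E_{p_n}$ is centered at $q$, so $q$ is not simple. Thus $q$ is a corner, and $p_n$ is good by Lemma \ref{monomiallemma}. If $p_n$ is simple, then $q$ has type $(0,\beta')$, and \eqref{crepant} applied to $\{y=0\}$ gives $1=d\beta'$. So $q$ is simple and $d=1$. After $b$ blowups along $\action C$ and a change of coordinates the germ is $(x^m,y)$, and again $p_n$ is good.

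In the remaining case the $p_n$ are corners and no pole contains infinitely many of them. They are then the successive centers of a monomial valuation $v$ at $p_0$ with rationally independent weights. Each non-zero rational function $g$ is a unit times a Laurent monomial at $p_n$ for large $n$, and it lies in $\mm_{p_n}$ for large $n$ if $v(g)>0$. The real valuation $v'(g)=v(g\circ f)$ also has rational rank two. Such a valuation is monomial, with rationally independent weights, in suitable coordinates $(x',y')$ at some point $q$ over $X$ \cite[Proposition 2.8]{ELS}. By blowing up its center finitely many more times, we may assume that both axes at $q$ are exceptional over $X$.

For large $n$, $f$ sends $p_n$ to $q$, and $x'\circ f$ and $y'\circ f$ are units times monomials. Their exponent vectors are independent because $v'(x')$ and $v'(y')$ are rationally independent. The pole $\action E_{p_n}$ is centered at $q$, so $q$ is polar and not simple. Both axes at $q$ are therefore poles, and $q$ is a corner. By Lemma \ref{monomiallemma}, $p_n$ is good.

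This contradiction completes Step 3. Let $\Sigma$ consist of $\Sigma_0$ and the bad points.
\end{proof}

\subsection{Ends}
Let $C$ be a simple pole, which is a smooth curve, and fix a point of $C$. The points over $X$ that lie on $C$ and represent this point form a sequence $z=(z_0<z_1<\cdots)$, each a child of the one before. They all have the same type $(0,\beta(z))$. We call $z$ an \emph{end} if $\beta(z)\neq0$. Ends are a special case of the $\eta$-points of \cite{DL}. Each point of type $(0,\beta)$ with $\beta\neq0$ belongs to exactly one end. The map $C\to\action C$ associates to $z$ a sequence $f(z)$ of the same sort on the simple pole $\action C$.

\begin{lem}
\label{ends}
Let $z$ be an end and suppose $z_j\notin\Sigma$. Then $f(z)$ is an end, and $\phi(z_j)=f(z)_{j'}$ for some $j'$. The germ between these points has the form $(x^my^b,y^d)$ with $0\leq b<d$. Moreover $\beta(z)=d\,\beta(f(z))$, and
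$$
\phi(z_{j+i})=f(z)_{j'+\lfloor(mi+b)/d\rfloor}\qquad\text{for all } i\geq0.
$$
\end{lem}

\begin{proof}
If $z_j$ is simple, the germ has the required form by Theorem \ref{normalforms}. If $z_j$ is a corner, the germ is $(x^ay^b,x^cy^d)$ with $a>c$ and $d>b$, and $\phi(z_j)$ has type $(\alpha',\beta')$ with $\alpha',\beta'\leq0$. By \eqref{crepant},
$$
0=a\alpha'+c\beta',\qquad\beta(z)=b\alpha'+d\beta'.
$$
The first equation gives $\alpha'=0$. The second gives $\beta(z)=d\beta'$, so $\beta'\neq0$ and hence $c=0$.

In both cases the germ from $z_{j+i}$ to $f(z)_{j'}$ is $(x^my^{mi+b},y^d)$. Each blowup along the pole in the target divides the first component by $y^d$. This gives the last formula.
\end{proof}

\section{Algebraic stability}
\label{stability}

We keep the assumptions and notation of \S\ref{local} until the proof of Theorem A.

\begin{lem}
\label{cascadelemma}
Let $(p_n)$ be a cascade of polar points. After finitely many terms are discarded, the following hold.
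\begin{enumerate}
\item No $p_n$ lies in $\Sigma$, and the $p_n$ are all corners or all simple.
\item $w(p_{n+1})\leq w(p_n)$ for all $n$.
\item If $r\notin\Sigma$ and $r\preceq p_n$, then $\phi(r)\preceq p_{n+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
The terms are distinct, so we may assume that they avoid $\Sigma$. By Theorem \ref{normalforms} and Lemma \ref{monomiallemma}, a corner is then followed by a corner and a simple point by a simple point. Suppose $p_n$ is free. Then $\action E_{p_n}$ is given by the monomial valuation at $\phi(p_n)$ with weights $(m,k+1)$. If $k+1=m$, then $\psi(p_n)=\phi(p_n)$. Otherwise this valuation is monomial with positive weights at the corner child of $\phi(p_n)$. So $p_{n+1}$ is either $\phi(p_n)$ or a corner. Since a cascade is not a $\phi$-orbit, its terms cannot all be free. This proves (1).

For simple points (2) and (3) are clear. For corners, (3) follows from Lemma \ref{monomiallemma}. That lemma and \eqref{crepant} also give
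$$
w(p_{n+1})\leq w(\psi(p_n))=w(p_n)/m(f,E_{p_n})\leq w(p_n).\qedhere
$$
\end{proof}

\begin{thm}
\label{nocascade}
In a cascade of polar points, all but finitely many terms have type $(0,0)$.
\end{thm}

\begin{proof}
Let $(p_n)$ be as in Lemma \ref{cascadelemma}. Points of type $(0,0)$ are the corners of weight zero. So if one term has this type, then so do all later ones. We assume that no term has type $(0,0)$ and derive a contradiction.

The $p_n$ are distinct and have bounded weight. This has two consequences.
\begin{itemize}
\item[(a)] If $r$ is a corner of type $(\alpha,\beta)$ with $\alpha,\beta<0$, then $r\preceq p_n$ for only finitely many $n$.
\item[(b)] If $z$ is an end and $i\leq j$, then there are only finitely many $n$ for which $z_i\preceq p_n$ but $z_j\not\preceq p_n$.
\end{itemize}
For (a), note that the two corner children of $r$ again have negative log discrepancies on both axes, and that they have larger weight than $r$. Statement (b) is trivial if the points of $z$ are simple. If they are corners, then the corner children of $z_k$ are $z_{k+1}$ and a point of type $(\beta(z),\beta(z))$, so (b) follows from (a).

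Say that the cascade \emph{accumulates} at an end $z$ if for every $j$ we have $z_j\preceq p_n$ for infinitely many $n$. In that case every $z_j$ is fragile.

\medskip\noindent\emph{The cascade accumulates at some end.}
Each $p_n$ is fragile, so there is a least $k$ with $\phi^k(p_n)\in\Sigma$. By Lemma \ref{cascadelemma}(3), $\phi^k(p_n)\preceq p_{n+k}$. As $\Sigma$ is finite, some $r\in\Sigma$ satisfies $r\preceq p_n$ for infinitely many $n$. The type of $r$ is not $(0,0)$, since those $p_n$ would inherit it. By (a), $r$ belongs to an end, and by (b) the cascade accumulates at this end.

\medskip\noindent\emph{The cascade accumulates at a periodic end.}
If it accumulates at $z$, then it accumulates at $f(z)$, by Lemmas \ref{ends} and \ref{cascadelemma}(3). Moreover, the $\phi$-orbit of the fragile point $z_0$ follows the ends $z,f(z),f^2(z),\dots$ until it enters $\Sigma$. So one of these ends contains a point of $\Sigma$. The same reasoning applies to each $f^i(z)$. Only finitely many ends contain points of $\Sigma$, so the orbit of $z$ is eventually periodic.

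\medskip\noindent\emph{The cascade cannot accumulate at a periodic end.}
Suppose it accumulates at an end $z$ of period $\ell$. Going around the cycle, Lemma \ref{ends} shows that each of the integers $d$ equals one, and hence that each $b$ is zero. Choose $J$ so large that $\phi^i(z_J)\notin\Sigma$ for $0\leq i<\ell$. The same then holds for all points $\geq z_J$. The germ at $\phi^i(z_J)$ has the form $(x^{m_i},y)$. Setting $e=m_0\cdots m_{\ell-1}$, we obtain an index $J'$ such that
$$
\phi^\ell(z_{J+i})=z_{J'+ei}\qquad\text{for all } i\geq0.
$$
If $e>1$ or $J'\geq J$, then $J'+ei\geq J+i$ for all large $i$. For such $i$ the $\phi$-orbit of $z_{J+i}$ never enters $\Sigma$, although this point is fragile. Therefore $e=1$ and $J'<J$.

So all $\ell$ germs are invertible. Suppose $z_J\preceq p_n$. Lemma \ref{basic}(3) shows that $p_{n+\ell}=\phi^\ell(p_n)$, and that this point has $J-J'$ fewer ancestors than $p_n$. Also $z_{J'}\preceq p_{n+\ell}$. If $z_J\preceq p_{n+\ell}$ we repeat the argument, but the number of ancestors cannot decrease forever. Hence there is $n'>n$ such that $z_{J'}\preceq p_{n'}$ and $z_J\not\preceq p_{n'}$. Since $n$ can be taken arbitrarily large, this contradicts (b).
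\end{proof}

\begin{proof}[Proof of Theorem D]
The parent of a point of type $(0,0)$ also has type $(0,0)$. By hypothesis there is no such point in $X$, so there is none over $X$. By Theorem \ref{nocascade} there is no cascade of polar points. The procedure in Proposition \ref{procedure} blows up only polar points, so it stops at an elaboration on which $f$ is algebraically stable.
\end{proof}

\begin{lem}
\label{istoric}
Suppose that $-\Div\eta$ is effective with simple normal crossing support on $X$, and that two simple poles of $\eta$ meet. Then $\eta$ is toric.
\end{lem}

\begin{proof}
Let $C$ be one of the two poles. The Poincar\'e residue of $\eta$ along $C$ has no zeros, and it has a simple pole at the crossing. So $C$ is rational and the residue has exactly one other pole, also simple. There $C$ meets a simple pole of $\eta$ again. Continuing, we find a cycle of rational curves. Now $\kod(X)=-\infty$, and on an irrational ruled surface all rational curves lie in fibers, which contain no cycles. Hence $X$ is rational.

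By \cite[Proposition B]{DL}, if $\eta$ is not toric then it is birationally equivalent to a zero-free form on $\cp^2$ whose polar divisor is a smooth cubic or a triple line. In those cases there is no point of type $(0,0)$ over $\cp^2$. But there are infinitely many over $X$, and all but finitely many points over $X$ lie over any other given model.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose first that $\eta$ has no zeros on $S$. Any elaboration is dominated by an elaboration $X$ on which $\Delta=-\Div\eta$ has simple normal crossing support. If $\eta$ is not toric, then Lemma \ref{istoric} and Theorem D give a further elaboration on which $f$ is stable.

Suppose instead that $\eta$ is toric and $|\delta|=1$. At a point of type $(0,0)$ we have $\eta=u\,\frac{dx\wedge dy}{xy}$ for a unit $u$. Up to sign, $u(0)$ is independent of the adapted coordinates and is unchanged on passing to a corner child. Passing to corners that lie over $\cp^2$ with its standard toric form, we see that $\pm u(0)$ is the same at all points of type $(0,0)$.

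Let $p\notin\Sigma$ be such a point. Then $\phi(p)$ is a corner with $w(\phi(p))\leq w(\psi(p))=0$, so it has type $(0,0)$ too. The equation $f^*\eta=\delta\eta$ shows that the monomial germ from $p$ to $\phi(p)$ has $ad-bc=\pm\delta$. Since $a>c\geq0$ and $d>b\geq0$, we have
\begin{equation}
\label{determinant}
ad-bc\geq a+d-1.
\end{equation}
Hence $a=d=1$ and $b=c=0$. The germ is invertible, so $\phi(p)=\psi(p)$. By Theorem \ref{nocascade}, a cascade of polar points would eventually be a $\phi$-orbit, which is impossible. So Proposition \ref{procedure} again gives a stable elaboration. This proves that $f$ is corrigible.

Now let $\eta$ be arbitrary. If it has no zeros on some model, we are done by the above. If $f$ is birational, it has a stable model by \cite[Theorem 0.1]{DF}. Otherwise let $\rho:X\to B$, $\sigma$ and $P$ be as in Proposition \ref{trichotomy}. For a finite $\sigma$-invariant set $Q\subset B$, let $G_Q$ be the pullback by $\rho$ of the reduced divisor $Q$. Since $\sigma$ is an automorphism,
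$$
\ord_E(G_Q)=m(f,E)\ord_{\action E}(G_Q)\qquad\text{for every prime } E.
$$
So adding a multiple of $G_Q$ to a divisor preserves \eqref{crepant}. In particular $f$ is crepant for $\Delta=NG_P-\Div\eta$, which is effective for large $N$. Replace $(X,\Delta)$ by an elaboration with simple normal crossings.

Let $Q\subset B$ be the finite set of images of the points of type $(0,0)$ for $\Delta$. Over each $t\in Q$ there are infinitely many such points, so one of them, $p$, lies outside $\Sigma$. As above $\phi(p)$ has type $(0,0)$, and it lies over $\sigma(t)$. Hence $\sigma(Q)=Q$, and $f$ is crepant for $\Delta+2G_Q$.

In this divisor every curve over $Q$ has coefficient at least two. To restore simple normal crossings we blow up singular points of the support that lie over $Q$. The divisor has multiplicity at least three at each of them, so the new curves also have coefficient at least two. On the resulting surface every crossing over $Q$ involves a fiber component, and nothing has changed elsewhere. So no two components of coefficient one meet, and Theorem D gives a stable model.
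\end{proof}

\begin{proof}[Proof of Corollary B]
The number $\lambda_1$ is a birational invariant. On a stable model it is an eigenvalue of $f^*$ acting on the N\'eron--Severi lattice, so it is an algebraic integer.

A map with non-zero constant Jacobian preserves $dx\wedge dy$. This form has no zeros on $\cp^2$. It is not toric, because it has a triple pole and toric forms have only simple poles on every model. So there is an elaboration $\pi:Y\to\cp^2$, necessarily over the line at infinity, on which $f$ is stable. If $H$ is the pullback of a line, then $\deg f^n=(f_Y^*)^nH\cdot H$. The Cayley--Hamilton theorem gives the recurrence.
\end{proof}

\section{The toric case}
\label{toric}

Let $\eta=\frac{dx\wedge dy}{xy}$. We recall the following from \cite[Theorem E and \S6]{DL}. The poles of $\eta$ correspond to rational rays in $\R^2$, a vector $(i,j)$ giving the monomial valuation with weights $i,j$ on $x,y$. If $f$ preserves $\eta$, then $\action$ acts on poles through a continuous, integral, piecewise linear map $T_f:\R^2\to\R^2$. The map $T_f$ covers the circle of rays $\lambda_2/|\delta|$ times, and $T_{f\circ g}=T_f\circ T_g$.

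\begin{eg}
\label{monomial}
For an integer $\delta\geq2$, the map $f(x,y)=(xy^{-\delta},x)$ satisfies $f^*\eta=\delta\eta$. The eigenvalues of $T_f$ are the non-real roots of $t^2-t+\delta$. Their ratio $\zeta$ satisfies $\zeta+\zeta^{-1}=\delta^{-1}-2$, so it is not a root of unity. Hence $T_f$ has irrational rotation number. By \cite{Fa} or \cite[Theorem F]{DL}, no iterate of $f$ has a stable model.
\end{eg}

\begin{eg}
\label{cayley}
The quotient of the torus by the involution $(x,y)\mapsto(1/x,1/y)$ is birational to the classical Cayley cubic, which is a rational surface. This leads to the map
$$
g(x,y)=\left(\frac{xy-1}{y-x},\ \frac{x(y+1)^2}{y(x+1)^2}\right).
$$
Indeed, put $s=\frac{x-1}{x+1}$ and $t=\frac{y-1}{y+1}$. The field of invariants of the involution is generated by $r=s/t$ and $z=t^2$, and $g=\bigl(\frac{1+r}{1-r},\frac{1-r^2z}{1-z}\bigr)$ is birational in $(r,z)$. So $\lambda_2(g)=2$. Moreover
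$$
g^*\eta=\frac{2\,dr\wedge dz}{(1-r^2z)(1-z)}=\frac{4\,ds\wedge dt}{(1-s^2)(1-t^2)}=\eta.
$$
Thus the toric case $|\delta|=1$ of Theorem A includes non-invertible maps, such as the compositions of $g$ with birational maps preserving $\eta$. For these, $T_f$ is not a homeomorphism and \cite[Theorem F]{DL} does not apply. Compare the discussions in \cite[\S6]{DL} and \cite[\S3]{DR}, and the conjecture of Galkin recorded in \cite{Be}, to which $g$ is a counterexample.

Reading off orders of vanishing gives
$$
T_g(i,j)=\bigl(\min\{i+j,0\}-\min\{i,j\},\ |i|-|j|\bigr).
$$
This map is even. On the four octants of the upper half plane, taken counterclockwise, it is given by the linear maps
\begin{equation}
\label{pieces}
(-j,\,i-j),\qquad(-i,\,i-j),\qquad(-i,\,-i-j),\qquad(j,\,-i-j),
\end{equation}
each of determinant one.
\end{eg}

\begin{proof}[Proof of Proposition E]
First let $f(x,y)=g(x^2,y^2)$, so that $(\delta,\lambda_2)=(4,8)$ and $T_f=2T_g$. Work over any elaboration of $\cp^2$. At a corner $p\notin\Sigma$, the exponent matrix of the germ from $p$ to $\phi(p)$ is the matrix of a linear piece of $T_f$ with respect to two bases of $\Z^2$. So it is twice a unimodular matrix. By \eqref{determinant} applied to that unimodular matrix, the germ is $(x^2,y^2)$. Hence $\phi(p)=\psi(p)$. As in the proof of Theorem A, there is no cascade of polar points, and $f$ is corrigible.

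Now let $f=h\circ g$, where $h(x,y)=(x^3y^{-2},x^2y^3)$. Then $(\delta,\lambda_2)=(13,26)$, and
$$
T:=T_f=L\circ T_g,\qquad L=\begin{pmatrix}3&-2\\2&3\end{pmatrix}.
$$
Let $v=(i,j)\neq0$, and let $M\geq\mu$ be the numbers $|i|,|j|$ in order. Then $|T_gv|^2=\mu^2+(M-\mu)^2$ lies between $M^2/2$ and $M^2$. Since $L$ multiplies lengths by $\sqrt{13}$, we get
\begin{equation}
\label{norms}
\tfrac{13}{4}|v|^2\leq|Tv|^2\leq13|v|^2,
\end{equation}
with equality on the right only on the axes. The induced circle map has angular derivative $13|v|^2/|Tv|^2$, which exceeds one except at finitely many points. So its lift lengthens every interval of length at least $\epsilon$ by an amount bounded below in terms of $\epsilon$. It follows that every arc is mapped onto the whole circle by all large iterates of $T$.

We claim that no rational ray is periodic. Modulo $13$, the matrix $L$ has image spanned by $(1,5)$ and kernel spanned by $(1,8)$. The maps \eqref{pieces} take $(1,5)$ to non-zero multiples of $(1,6)$ or $(1,4)$. So every linear piece of $T^n$ has $(1,5)$ as an eigenvector modulo $13$, with non-zero eigenvalue. As its determinant is $13^n$, its trace is prime to $13$. Suppose $T^nv=\nu v$, with $v\in\Z^2$ primitive, $n\geq1$ and $\nu>0$. The two eigenvalues of a piece containing $v$ are then integers with product $13^n$ and sum prime to $13$. So $\nu=1$ or $\nu=13^n$. Both values contradict \eqref{norms}, which proves the claim.

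Suppose finally that $F=f^n$ is algebraically stable on a model $Y$. Since $Y$ is rational, $\eta$ has a pole $C\subset Y$. By the claim, the orbit of $C$ under $F_\sharp$ is infinite. So $F_Y$ contracts some pole to a point $p\in Y$, and by stability all iterates of $F_Y$ are holomorphic at $p$. The rays whose monomial valuations are centered at $p$ form a non-empty set. This set is open, since it is defined by positivity of the valuation on finitely many affine coordinate functions vanishing at $p$. Hence some iterate of $T^n$ maps a ray in this set, necessarily a rational one, to the ray of $C$. So some iterate of $F_\sharp$ takes a prime centered at $p$ to the curve $C\subset Y$. This is impossible for a map that is holomorphic at $p$.
\end{proof}

\begin{thebibliography}{BHPV}

\bibitem[Ab]{Ab} M.~Abboud, \emph{On the dynamics of endomorphisms of affine surfaces}, arXiv:2311.18381.

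\bibitem[BHPV]{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact complex surfaces}, second edition, Springer, 2004.

\bibitem[BDJ]{BDJ} J.~Bell, J.~Diller and M.~Jonsson, \emph{A transcendental dynamical degree}, Acta Math. \textbf{225} (2020), 193--225.

\bibitem[Be]{Be} G.~Belousov, \emph{Rational endomorphisms of plane preserving a rational volume form}, arXiv:1612.08271.

\bibitem[Bi1]{Bi1} R.~A.~P.~Birkett, \emph{On the stabilisation of rational surface maps}, arXiv preprint.

\bibitem[Bi2]{Bi2} R.~A.~P.~Birkett, \emph{Algebraic stability for skew products}, arXiv:2408.02658.

\bibitem[CP]{CP} S.~D.~Cutkosky and O.~Piltant, \emph{Monomial resolutions of morphisms of algebraic surfaces}, Comm. Algebra \textbf{28} (2000), 5935--5959.

\bibitem[DeF]{DeF} L.~DeMarco and X.~Faber, \emph{Degenerations of complex dynamical systems II: analytic and algebraic stability}, with an appendix by J.~Kiwi, Math. Ann. \textbf{365} (2016); arXiv:1309.7103.

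\bibitem[DDG]{DDG} J.~Diller, R.~Dujardin and V.~Guedj, \emph{Dynamics of meromorphic maps with small topological degree I: from cohomology to currents}, Indiana Univ. Math. J. \textbf{59} (2010), 521--561.

\bibitem[DF]{DF} J.~Diller and C.~Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. \textbf{123} (2001), 1135--1169.

\bibitem[DL]{DL} J.~Diller and J.-L.~Lin, \emph{Rational surface maps with invariant meromorphic two-forms}, Math. Ann. \textbf{364} (2016), 313--352; arXiv:1308.2567.

\bibitem[DR]{DR} J.~Diller and R.~Roeder, \emph{Energy, equilibrium measure and entropy for toric surface maps}, arXiv:2509.04278.

\bibitem[ELS]{ELS} L.~Ein, R.~Lazarsfeld and K.~Smith, \emph{Uniform approximation of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math. \textbf{125} (2003), 409--440.

\bibitem[Fa]{Fa} C.~Favre, \emph{Les applications monomiales en deux dimensions}, Michigan Math. J. \textbf{51} (2003), 467--475.

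\bibitem[FJ]{FJ} C.~Favre and M.~Jonsson, \emph{Dynamical compactifications of $\C^2$}, Ann. of Math. (2) \textbf{173} (2011), 211--249.

\bibitem[FS]{FS} J.~E.~Forn{\ae}ss and N.~Sibony, \emph{Complex dynamics in higher dimension II}, in Modern methods in complex analysis, Ann. of Math. Stud. \textbf{137}, Princeton Univ. Press, 1995, 135--182.

\end{thebibliography}

\end{document}
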